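\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{claim}[Theorem]{Claim}

\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Baxter numbers in arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Baxter numbers count the bipolar orientations of planar maps. We treat the same problem on every closed orientable surface. In genus $g$ the number of bipolar oriented maps with $n$ edges is asymptotic to $c_g\,8^n n^{4g-4}$ with $c_g>0$. The generating function is a linear combination, with algebraic coefficients, of $1$, the series $\sum_{n,k}\binom nk^3t^n$ and its derivative; in particular the numbers are P-recursive. We also prove, in every positive genus and for all $0<q<4$, the asymptotic formula predicted by Liouville quantum gravity for maps weighted by the self-dual $q$-state Potts model.
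\end{abstract}
\maketitle

\section{Introduction}
The Baxter numbers $1,2,6,22,92,\ldots$ count Baxter permutations~\cite{CGHK}, and they also count plane bipolar orientations~\cite{Bax,BBF}. The second interpretation makes sense on any surface. A \emph{map} of genus $g$ is a connected graph cellularly embedded in the closed oriented surface of genus $g$, and rooted at an oriented edge. A \emph{bipolar orientation} of a map is an acyclic orientation whose only source and only sink are the origin and the end of the root edge. Let $B_{g,n}$ be the number of maps of genus $g$ with $n$ edges endowed with a bipolar orientation. Then $B_{0,n+1}$ is the $n$th Baxter number, and~\cite{CGHK}
$$
B_{0,n}\sim \frac{4}{\pi\sqrt3}\,8^n n^{-4}.
$$
Planar bipolar orientations are well understood thanks to their encodings by non-intersecting paths and by walks in a quadrant~\cite{BBF,KMSW}. Fusy~\cite{Fusy} adapted the first encoding to the quotient of the sphere by a reflection, and so counted involutive Baxter permutations. The second one was recently adapted to the annulus~\cite{DHTY}. To our knowledge, neither the nature nor the order of growth of the sequence $(B_{g,n})_n$ was known for any $g\geq1$.

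There is a precise prediction, coming from the work of Knizhnik, Polyakov and Zamolodchikov, David, and Distler and Kawai~\cite{KPZ,David,DK}. If a critical model on rooted planar maps has a partition function of order $\mu^nn^{-\alpha}$, then in genus $g$ the order should be $\mu^nn^{\alpha(g-1)}$. The classical instances are undecorated maps, where $\alpha=5/2$~\cite{BC86}, and maps with a spanning tree, where $\alpha=3$~\cite{BCR}. For undecorated maps one also knows that the generating functions of all genera are algebraic~\cite{BC91}.

In this article we prove the counterparts of both facts for bipolar orientations. We study the sum $Z_{g,n}(x)$ of the Tutte polynomials $T_M(x,x)$ over the maps $M$ of genus $g$ with $n$ edges. For $x=1+\sqrt q$ this is the partition function of the self-dual Potts (or Fortuin--Kasteleyn) model, and its derivative at $x=0$ is $2B_{g,n}$. For every $g\geq 1$ we obtain:
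\begin{itemize}
\item an exact expression (Theorem~\ref{theo:exact})
$$
\sum_nB_{g,n}t^n=\alpha_0+\alpha_1F+\alpha_2F',\qquad F(t)=\sum_{n,k}\binom nk^3t^n,
$$
where $\alpha_0,\alpha_1,\alpha_2$ are algebraic functions of $t$ that depend on $g$;
\item the asymptotic formula (Theorem~\ref{theo:potts})
$$
Z_{g,n}(x)\sim c_g(x)\,(8x+8)^n\,n^{(1+\pi/\theta)(g-1)},\qquad x=1-2\cos\theta,\quad 0<\theta<\pi,
$$
with $c_g(x)>0$, for all $x\in(1,3)$ and all but finitely many $x\in(0,1)$;
\item the asymptotic formula (Theorem~\ref{theo:baxter})
$$
B_{g,n}\sim c_g\,8^n\,n^{4(g-1)},
$$
where $c_g$ is a positive element of $\QQ+\QQ\sqrt3/\pi$. On the torus, $c_1=\frac{2\sqrt3-\pi}{48\pi}$.
\end{itemize}
We expect that there are no exceptional values in $(0,1)$, but do not prove it.

The exact solution builds on earlier work. The decomposition into clusters is that of Kostov's height models~\cite{Kostov}. It was developed combinatorially, and solved in the planar case with elliptic functions, by Borot, Bouttier and Guitter~\cite{BBG}; see~\cite{BBM,BDS} for other results on the planar Potts model. The induction on the genus is an instance of the topological recursion of Eynard and Orantin~\cite{EO}, extended to loop and height models in~\cite{BE,BEO}. For the $O(n)$ loop model with positive weights, the critical exponents of generating functions in arbitrary topology were derived from it in~\cite{BE,BGF}. We prove the version that we need. What we add is the passage to the loop weight $-1$, where the partition function vanishes and bipolar orientations appear at first order, and the asymptotics of the coefficients. The latter requires showing that the leading constants are not zero. At $x=0$ the recursion has terms of both signs, and we use instead an encoding by walks.

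\vspace{.2cm}

\noindent\emph{Outline.} The proof has four steps: (i) express the Tutte polynomial in terms of coloured clusters, and write equations by deleting an edge; (ii) solve these equations by induction on the topology; (iii) encode sufficiently many bipolar oriented maps by quadrant walks with $2g$ long jumps; (iv) analyse the solution, using modular forms for the exact formula and Poisson summation for the asymptotic ones.

\section{Bipolar orientations and decorated maps}\label{sec:decorated}
The Tutte polynomial of a map $M$ with $v$ vertices is
$$
T_M(x,y)=\sum_S(x-1)^{k(S)-1}(y-1)^{k(S)+|S|-v},
$$
where $S$ runs over the sets of edges and $k(S)$ is the number of components of the spanning subgraph $S$. It has nonnegative coefficients. If $M$ has at least two edges, the constant term is zero, and the coefficients of $x$ and of $y$ are both equal to the number $\beta(M)$ of bipolar orientations~\cite{GZ}. Write $Z_g(x;t)=\sum_nZ_{g,n}(x)t^n$ and $B_g(t)=\sum_nB_{g,n}t^n$. For $g\geq1$ we thus have
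\begin{equation}\label{eq:deriv}
Z_g(0;t)=0,\qquad \partial_xZ_g(0;t)=2B_g(t).
\end{equation}
Throughout we set $u=x-1$, $t=s^2$ and $d=1/s$.

Assume for now that $u=\sqrt q$ with $q$ a positive integer. Consider the star graph on the \emph{colours} $0,1,\ldots,q$, with centre $0$, and let $A$ be its adjacency matrix. Put $m_0=1$ and $m_a=1/u$ for $a\geq1$, so that $Am=um$.

A \emph{cluster} is an unrooted map of any genus, possibly reduced to a vertex, that carries a colour. Two faces of degrees $k$ and $l$, with $k+l\geq 1$, in clusters of adjacent colours, can be replaced by a \emph{ring}. This is a cyclic strip of $k+l$ triangles, each having its base on one of the two faces and its apex on the other. A \emph{configuration} is a connected oriented surface made of clusters and rings. The faces that have not been replaced are called \emph{holes}; they are numbered, and each has a marked corner. A configuration gets a weight $s$ per triangle, and a weight $m_a^{v-e}$ per cluster of colour $a$ with $v$ vertices and $e$ edges.

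Given $M$ and $S$, colour the components of $S$ arbitrarily with $1,\ldots,q$. Give the colour $0$ to the components of the spanning subgraph of the dual map formed by the edges that do not cross $S$. In each corner of $M$, join the vertex to the dual vertex. This classical construction (see~\cite{BBG}) is a bijection onto the configurations without holes that are rooted at an inner edge of a ring. The total weight of the colourings of $(M,S)$ is $t^nu^{2k(S)+|S|-v}$. Hence for $g\geq1$ these rooted configurations are counted by $uZ_g$.

Let $W^g_{a_1,\ldots,a_b}(z_1,\ldots,z_b)$ be the generating function of the configurations of genus $g$ with $b\geq1$ holes, of colours $a_1,\ldots,a_b$, where the $j$th hole has weight $z_j^{-k-1}$ if its degree is $k$. The isolated vertex contributes $m_a/z$ to $W^0_a(z)$, and all other holes have positive degree. Maps of fixed genus are at most exponentially many. So, for bounded $g$ and $b$ and for small $s$, the coefficient corresponding to degrees $k_1,\ldots,k_b$ is at most $K^{k_1+\cdots+k_b}$, where $K\geq 3$ does not depend on $s$.

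For a vector $W(z)=(W_a(z))_a$ put
$$
(\cA W)(z)=A\,W(d-z),\qquad \wh W=W+\tfrac12\cA W.
$$
We write $J$ for a list of further pairs (colour, variable). In $\wh W^g_a(z,J)$ the hat acts on the first variable, and in two cases we add a correction:
\begin{align*}
\wh W^0_a(z)&=(1+\tfrac12\cA)W^0_a(z)-\tfrac12m_az,\\
\wh W^0_{a,a_j}(z,z_j)&=(1+\tfrac12\cA)W^0_{a,a_j}(z,z_j)+\frac{\delta_{a,a_j}}{2(z-z_j)^2}.
\end{align*}
The notation $\wh W^{g}_{a,a}(z,z,J)$ means that $1+\frac12\cA$ is applied to each of the first two variables, with no correction, and that these are then both set to $z$.

\begin{Lemma}\label{lem:loop}
Let $K'>K$, let $s$ be small, and let the variables of $J$ have modulus larger than $K'$. Then
\begin{equation}\label{eq:loop}
\wh W^{g-1}_{a,a}(z,z,J)+\sum_{\substack{g_1+g_2=g\\ J_1\sqcup J_2=J}}\wh W^{g_1}_a(z,J_1)\,\wh W^{g_2}_a(z,J_2)
\end{equation}
extends holomorphically from $K<|z|<K'$ to $|z|<K'$. Moreover, for $g\geq1$,
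\begin{equation}\label{eq:root}
2su\,Z_g=\sum_am_a\,[z^{-2}]W^g_a(z).
\end{equation}
\end{Lemma}
\begin{proof}
Delete the edge that follows the marked corner of the first hole. This multiplies the weight of the clusters by $m_a$. If the same hole lies on the other side of the edge, it is split in two. If another hole lies there, the two holes merge. Otherwise the edge is the base of a triangle, in a ring joining faces of degrees $k+1$ and $l$. We remove the ring, which creates a hole of degree $l$ and of an adjacent colour. The ring contributes $\binom{k+l}{l}s^{k+l+1}=[z^k](d-z)^{-l-1}$. In the first and third cases, either the surface is disconnected or its genus decreases by one. Hence, up to nonnegative powers of $z$,
\begin{multline*}
m_azW^g_a(z,J)\equiv(1+\cA_{z'})W^{g-1}_{a,a}(z,z',J)\big|_{z'=z}\\
+\sum W_a^{g_1}(z,J_1)\,(1+\cA)W_a^{g_2}(z,J_2)+\sum_{j:\,a_j=a}\frac{W^g_a(z,J\setminus j)}{(z-z_j)^2}.
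\end{multline*}
The functions $\cA W$ and the two corrections are holomorphic in $|z|<K'$, so completing the square gives the first statement.

A hole of degree $1$ is bounded by a loop, which is the base of a triangle. Collapsing the hole and the triangle gives a rooted configuration without holes, and multiplies the weight by $m_a/s$. Each rooted configuration is obtained twice, once from each side of its root ring. This proves~\eqref{eq:root}.
\end{proof}

\section{Solving the equations}\label{sec:solving}
We parametrize $t$ by a number $h>0$. Put $p=e^{-h}$, $C_k=2\cosh kh$, and
\begin{equation}\label{eq:param}
N=\sum_{k\geq1}\frac{k\tanh(kh/2)}{C_k+u},\qquad D=\sum_{k\in\ZZ}\frac{2+u}{C_k+u},\qquad r=N^{-1/2},\qquad d=rD.
\end{equation}
Thus $t=N/D^2=p+O(p^2)$. Define
$$
z(\zeta)=\frac d2-r\sum_{k\in\ZZ}\frac{e^{ik\zeta}}{2\cosh(kh/2)},\qquad f_u(\zeta)=\sum_{k\geq1}\frac{\sinh(kh/2)}{C_k+u}\sin k\zeta .
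$$
Up to affine changes of variables, $z$ is the Jacobi function $\mathrm{dn}$. It is even and $2\pi$-periodic, satisfies $z(\zeta+ih)=d-z(\zeta)$, has simple critical points at $0$ and $\pi$, and has a simple pole of residue $ir$ at $ih/2$. It maps the cylinder $\{0<\im\zeta<2h\}/2\pi\ZZ$ onto the complement of $I=[z(0),z(\pi)]$ in the Riemann sphere, identifying only $\zeta$ with $2ih-\zeta$. Hence
$$
G=-r\sum_{k\geq1}\frac{\cos k(\zeta-ih)-\cosh(kh/2)}{\cosh(kh/2)\,(C_k+u)}
$$
is a holomorphic function of $z$ outside $I$. It vanishes at $\zeta=ih/2$ with derivative $-irN$, so $G\sim1/z$ at infinity. Comparing Fourier coefficients gives
\begin{equation}\label{eq:Ghat}
\wh G:=G(z)+\tfrac u2G(d-z)-\tfrac z2=-2ir\,f_u(\zeta).
\end{equation}
As $h\to\infty$ we have $z\to-2\cos\zeta$ and $\wh G\to-i\sin\zeta$, uniformly on compact sets.

\begin{claim}\label{claim:disc}
For $h$ large, $W^0_a=m_aG$, and hence $\wh W^0_a=m_a\wh G$.
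\end{claim}
\begin{proof}
Since $\wh G$ is odd in $\zeta$, its square is a holomorphic function of $z$ across $I$. For $G=\sum\mu_kz^{-k-1}$ this means that
$$
\mu_0=1,\qquad \mu_{k+1}=\sum_{j+l=k-1}\mu_j\mu_l+u\sum_{j,l\geq0}\binom{j+l}{l}s^{j+l+1}\mu_{k+j}\mu_l .
$$
For $h$ large, $G$ is the Cauchy transform of the probability density $2rf_u/\pi$ on $I\subset[-3,3]$, so $|\mu_k|\leq K^k$. By Lemma~\ref{lem:loop}, the relation $Am=um$, and induction on the power of $s$ and on $k$, the coefficients $\mu_k'$ of $W_a^0/m_a$ do not depend on $a$ and satisfy the same system. Subtracting the two systems shows that $\delta=\sup_k|\mu_k-\mu'_k|/(K+2)^k$ satisfies $\delta\leq(\frac1{K+2}+O(s))\delta$. So $\delta=0$.
\end{proof}

From now on we use differentials $w=W\,\dd z$ and $\wh w=\wh W\,\dd z$, and similarly in several variables. Let $\cP$ be the space of vectors $w=(W_a\,\dd z)_a$ such that:
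\begin{itemize}
\item each $W_a$ is holomorphic outside $I$ and is $O(z^{-2})$ at infinity;
\item $\wh w/\dd\zeta$ extends to an even meromorphic function of $\zeta$ near the real axis, with poles only at $0$ and $\pi$ modulo $2\pi$.
\end{itemize}
Any even principal parts at $0$ and $\pi$ are those of a unique vector $\rho(\zeta)$ of linear combinations of positive powers of $\sin^{-2}(\zeta/2)$ and of $\cos^{-2}(\zeta/2)$. Write $\rho=\sum_{k\geq1}\rho_ke^{ik\zeta}$ for $\im\zeta>0$, and put $\kappa_k=2\sinh (kh)\,(C_k-A)^{-1}=1+O(p^k)$.

\begin{Lemma}\label{lem:P}
Assume that all the matrices $C_k-A$, $k\geq 1$, are invertible. There is exactly one $w\in\cP$ such that $\wh w/\dd\zeta$ has the principal parts of $\rho$. It is given by
$$
\frac{w}{\dd\zeta}=2i\sum_{k\geq1}(C_k-A)^{-1}\rho_k\sin k(\zeta-ih),\qquad
\frac{\wh w}{\dd\zeta}=\rho+\sum_{k\geq1}(\kappa_k-1)\rho_k\cos k\zeta .
$$
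\end{Lemma}
\begin{proof}
The first condition defining $\cP$ says that $w/\dd\zeta$ is holomorphic on the cylinder and odd about $ih$, so that it is a series $\sum_{k\geq 1} c_k\sin k(\zeta-ih)$. Since $z'(\zeta+ih)=-z'(\zeta)$, we get
\begin{equation}\label{eq:hatw}
\wh w/\dd\zeta=\sum_{k\geq1}\Big(\tfrac12(C_k-A)c_k\sin k\zeta-i\sinh (kh)\,c_k\cos k\zeta\Big).
\end{equation}
The difference with $\rho$ is even and holomorphic across the real axis if and only if $\frac12(C_k-A)c_k=i\rho_k$ for all $k$.
\end{proof}

Fix a strip $U=\{|\im\zeta|<\mathrm{const}\}$ and a number $K'$ such that, for $h$ large, $z(U)$ contains the disc $|z|\leq K+1$ and lies in the disc $|z|<K'$. For $h$ large, the zeros of $\wh G$ in $U$ are the points of $\pi\ZZ$, and they are simple.

We first treat the cylinder, that is, $g=0$ and $b=2$. By Lemma~\ref{lem:loop}, $\wh W^0(z,z')$ is a holomorphic function of $z$ divided by $\wh G$. So $\wh w^0/\dd\zeta$ is even and holomorphic in $U$. With $z'=z(\zeta')$ and the Weierstrass function of periods $2\pi$ and $2ih$, the correction term is the identity matrix times
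$$
\frac{\dd z\,\dd z'}{2(z-z')^2}=\frac{\wp(\zeta-\zeta')-\wp(\zeta+\zeta')}2\,\dd\zeta\,\dd\zeta'=-\sum_{k\geq1}\frac{k\sin k\zeta\,\sin k(\zeta'-ih)}{\sinh kh}\,\dd\zeta\,\dd\zeta'.
$$
It must cancel the sine terms of~\eqref{eq:hatw}. This determines the $c_k$, and gives the matrix
\begin{equation}\label{eq:cyl}
\wh w^0(\zeta,\zeta')=-2i\sum_{k\geq1}k\,(C_k-A)^{-1}\cos k\zeta\,\sin k(\zeta'-ih)\,\dd\zeta\,\dd\zeta'.
\end{equation}
In the variable $\zeta'$, this is the formula of Lemma~\ref{lem:P} with $\rho_k=-k\cos k\zeta$. Applying $1+\frac12\cA$ in that variable therefore gives
\begin{equation}\label{eq:Omega}
\Omega=\Big(\frac1{8\sin^2\frac{\zeta-\zeta'}2}+\frac1{8\sin^2\frac{\zeta+\zeta'}2}-\sum_{k\geq1}k(\kappa_k-1)\cos k\zeta\cos k\zeta'\Big)\dd\zeta\,\dd\zeta'.
\end{equation}

The rest of the computation is local. Call \emph{site} a pair $\iota=(a,\eps)$, where $a$ is a colour and $\eps\in\{0,\pi\}$. At each $\eps$ choose a local coordinate $\tau$ that is odd in $\zeta-\eps$, and identify differentials with their coefficients in this coordinate. Define $Y_\eps$, $\Lambda_\eps$ and $R_{\iota\iota'}$ by
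\begin{equation}\label{eq:data}
Y_\eps\,\dd\tau=4ir\,f_u\,\dd z,\qquad \Lambda_\eps=2ir\,f_{-u},\qquad
\frac{\Omega_{aa'}}{\dd\tau\,\dd\tau'}=\delta_{\iota\iota'}\frac{\tau^2+\tau'^2}{(\tau^2-\tau'^2)^2}+R_{\iota\iota'}(\tau,\tau').
\end{equation}
The function $Y_\eps$ is even with a double zero, $\Lambda_\eps$ is odd, and $R_{\iota\iota'}$ is holomorphic and even in each variable. Expanding~\eqref{eq:cyl} at the site $\iota$ gives
\begin{equation}\label{eq:basis}
\wh w^0_a(\tau,\cdot)=\sum_{j\geq0}\tau^{2j}\phi_{\iota,j},\qquad
\wh\phi_{\iota,j}=\delta_{\iota\iota'}\frac{2j+1}{\tau'^{\,2j+2}}+[\tau^{2j}]R_{\iota\iota'}(\tau,\tau')\ \text{ at the site }\iota'.
\end{equation}
By Lemma~\ref{lem:P}, the $\phi_{\iota,j}$ form a basis of $\cP$. Since $A_{aa}=0$, the form $\wh w^0_{a,a}(\tau,\tau)$ is the restriction to the diagonal of $\Omega_{aa}-\frac12\dd z\,\dd z'/(z-z')^2$. Since $z$ is even in $\tau$, we have $\dd z\,\dd z'/(z-z')^2=(\tau-\tau')^{-2}-(\tau+\tau')^{-2}+O(\tau\tau')$. Hence
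\begin{equation}\label{eq:diag}
\wh w^0_{a,a}(\tau,\tau)=\frac1{4\tau^2}+R_{\iota\iota}(0,0)+O(\tau^2).
\end{equation}

\begin{Lemma}\label{lem:rec}
Let $2g-2+b>0$ and let $h$ be large. The form $w^g$ with $b$ holes belongs to $\cP^{\otimes b}$. At the site $(a,\eps)$, the principal part of $\wh w^g_a(\tau,J)$ is that of
\begin{equation}\label{eq:rec}
\frac1{m_aY_\eps(\tau)}\Big(\wh w^{g-1}_{a,a}(\tau,\tau,J)+{\sum}'\,\wh w^{g_1}_a(\tau,J_1)\,\wh w^{g_2}_a(\tau,J_2)\Big),
\end{equation}
where the sum is as in~\eqref{eq:loop}, without the two terms in which some $(g_j,J_j)$ is $(0,\emptyset)$. Moreover, for $g\geq1$,
\begin{equation}\label{eq:Zres}
Z_g=\frac1{2su}\sum_{a,\eps}m_a\Res_{\tau=0}\Lambda_\eps(\tau)\,\wh w^g_a(\tau).
\end{equation}
\end{Lemma}
\begin{proof}
We use induction on $2g-2+b$. Multiply~\eqref{eq:loop} by $\dd z^2$. The two omitted terms add up to $2m_a\wh G\,\dd z\,\wh w^g_a=-m_aY\,\wh w^g_a$. The other terms are even and meromorphic in $U$, with poles in $\pi\ZZ$. The total is even and holomorphic in $U$, and vanishes to order at least two on $\pi\ZZ$. So $\wh w^g_a$ extends to an even meromorphic form on $U$, with the stated principal parts and no other poles. As $\cA W^g$ is holomorphic in $|z|<K'$, it follows that $W^g=\wh W^g-\frac12\cA W^g$ is holomorphic outside $I$. Thus $w^g\in\cP$ in its first variable. By~\eqref{eq:basis} and induction, its coordinates in the basis $(\phi_{\iota,j})$ belong to $\cP^{\otimes(b-1)}$.

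For $w\in\cP$, the coefficient $[z^{-2}]W$ is $-ir$ times the value of $w/\dd\zeta$ at $ih/2$. Apply $\sum_{a'}m_{a'}[z'^{-2}]$ to the row $a$ of~\eqref{eq:cyl}. As $Am=um$, the result is $m_a\,\dd\Lambda$. So this linear form sends $\phi_{\iota,j}$ to $m_a(2j+1)[\tau^{2j+1}]\Lambda_\eps$, and~\eqref{eq:Zres} follows from~\eqref{eq:root}.
\end{proof}

Unfolding the recursion, we see that~\eqref{eq:Zres} has the following shape.
\begin{itemize}
\item[$(*)$] The quantity $2suZ_g$ is a finite combination, with positive rational coefficients that do not depend on $q$, of sums over sites of products of: one coefficient of $m_a\Lambda_\eps$; exactly $2g-1$ coefficients of series $1/(m_aY_\eps)$, one of them at the same site as $\Lambda$; coefficients of $R$; and Kronecker symbols $\delta_{\iota\iota'}$.
\end{itemize}
We can now let $u$ vary. Denote by $\Omega^\lambda$ the scalar kernel obtained from~\eqref{eq:Omega} by replacing $A$ with a number $\lambda$. Since $A^3=u^2A$,
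\begin{equation}\label{eq:spectral}
\Omega=\Omega^0\,\mathrm{Id}+\frac{\Omega^u-\Omega^{-u}}{2u}\,A+\frac{\Omega^u+\Omega^{-u}-2\Omega^0}{2u^2}\,A^2 .
\end{equation}
The entries of $A$, $A^2$ and $m$ are zero or powers of $u$, and they depend only on which indices are $0$. Each free sum over the nonzero colours thus gives a factor $q=u^2$. Once these sums are performed, the right-hand side of~\eqref{eq:Zres} is an expression $\cE_g(u,h)$ that makes sense for all $u\neq0$. It is a polynomial over $\QQ[u,1/u]$ in the coefficients of $1/Y$, $\Lambda/s$, $\Omega^0$ and $\Omega^{\pm u}$.

The recursion only involves differentials and their principal parts, and it can be run on arbitrary formal series $Y,\Lambda,\Omega^0,\Omega^{\pm u}$ with the above parities and singularities. Its output does not depend on the coordinates $\tau$. This is an identity between Laurent polynomials in $u$, so it persists for all $u\neq0$.

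Finally, take $\tau=\zeta-\eps$. Then $\cE_g(u,h)$ and $Z_g(1+u;N/D^2)$ are Laurent series in $p^{1/2}$ with coefficients in $\CC[u,1/u]$, because the series that get inverted have constant leading coefficients. They agree for infinitely many values of $u$. We have proved:

\begin{Theorem}\label{theo:param}
For $g\geq1$, $u\in\CC\setminus\{0\}$ and $h$ large, $Z_g(1+u;N/D^2)=\cE_g(u,h)$. In particular, by~\eqref{eq:deriv}, $\cE_g(-1,h)=0$, and at $u=-1$ we have $B_g(N/D^2)=\frac12\partial_u\cE_g(u,h)$.
\end{Theorem}

\section{Encoding by paths}\label{sec:paths}
In this section we prove a lower bound on $B_{g,n}$. Given a map and a spanning tree, walk around the tree from the root and list the $2n$ half-edges in the order in which they are met. Join the two halves of each edge by a \emph{chord}, blue for the edges of the tree and red for the others. This is a bijection onto the two-coloured chord diagrams in which the blue chords do not cross~\cite{WL}. The genus of the map is that of the one-vertex map formed by the red chords.

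Order the edges by their first half-edge. Call an edge \emph{active} if it is minimal in its fundamental cocycle (for a blue edge) or cycle (for a red edge). Bernardi~\cite{Ber} proved, in any genus, that $T_M(x,y)$ counts spanning trees with a weight $x$ per active blue edge and $y$ per active red edge. A blue edge lies on the fundamental cycle of a red edge exactly when the two chords cross.

Let us reverse the diagram and read it from left to right, so that each chord is \emph{opened} and later \emph{closed}. Say that a chord is \emph{covered} if, when it is closed, a younger chord of the other colour is open. Extracting the coefficient of $x^1y^0$, we find that $B_{g,n}$ is the number of diagrams of genus $g$ with $n$ chords in which the last chord to be closed is blue and all others are covered.

We keep the open blue chords in one stack and the open red chords in another, and call \emph{position} the pair of their heights. We use two kinds of \emph{steps}, for $j\geq0$:
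\begin{center}
\begin{tabular}{rcl}
open a blue chord, then close the top $j$ red chords & $\leftrightarrow$ & $(1,-j)$,\\
open a red chord, then close the top $j$ blue chords & $\leftrightarrow$ & $(-j,1)$.
\end{tabular}
\end{center}
The chords closed in a step are covered. Give the weight $1/4$ to each opening and $1/2$ to each closing, so that a diagram has weight $8^{-n}$. The weights $2^{-j-2}$ of the steps form a probability distribution on $\ZZ^2$. It is centred and strongly aperiodic, with exponential tails and correlation $-1/2$. After normalizing the covariance, the quadrant $\mathbb N^2$ becomes a cone of angle $\pi/3$. The local limit theorem of Denisov and Wachtel~\cite[Theorem~5]{DW}, applied to the walk and to its reversal, gives the following estimate.
\begin{itemize}
\item[(DW)] Let $k$ be large, and let $P\in\ZZ^2$ be such that $P/\sqrt k$ lies in a fixed compact subset of $(0,\infty)^2$. The probability of going in $k$ steps, inside $\mathbb N^2$, from $(0,0)$ to $P$ is at least $ck^{-5/2}$ with $c>0$. The same holds from $P$ to $(1,0)$.
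\end{itemize}

To create handles we use two other ways of closing a red chord. A \emph{cut} closes a chord of the red stack other than the top one, and sets aside the chords $e_1,\ldots,e_a$ that lie above it, listed from bottom to top. The following \emph{paste} closes one of these, say $e_j$, and pushes $e_{j+1},\ldots,e_a,e_1,\ldots,e_{j-1}$ on the stack, in this order.

To interpret these rules, thicken the part of the red diagram read so far into a ribbon graph, with the open chords as dangling half-edges. By induction, the stack lists the half-edges along the boundary component through the current point, and the chords set aside are those along another component. Closing a chord of the stack splits a boundary component, whereas a paste merges two of them. By Euler's formula, a complete diagram with $g$ pastes has genus $g$.

A \emph{jump} consists in opening a red chord, performing a cut or a paste, and then reading a word in the letters blue and red, each letter closing the top chord of its colour. The words of any given length have total weight $1$, so long jumps are not penalized. (A free binary word plays a similar role in the sink-code of~\cite{Fusy}.)

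\begin{Lemma}\label{lem:lower}
For $g\geq1$ there is $c>0$ such that, for all large integers $L$,
$$
\sum_{n\leq(4g+4)L^2}B_{g,n}8^{-n}\geq c\,L^{8g-6}.
$$
\end{Lemma}
\begin{proof}
The value of $c>0$ may change from line to line. Call \emph{climb} a sequence of $k$ steps, with $L^2\leq k\leq 2L^2$, whose displacement is in $[2L,3L]^2$ and during which neither coordinate drops more than $L$ below its initial value. By Donsker's theorem, the climbs have total weight at least $cL^2$. From a position $(X,X')$ with $X,X'\geq6L$, build a \emph{handle} in four stages:
\begin{enumerate}
\item a climb;
\item a jump that cuts at a height in $[X'-2L,X'-L]$, with a word of length less than $L$;
\item a climb;
\item a jump that pastes at any of the chords set aside, with a word of length less than $L$.
\end{enumerate}
The stacks never become empty, and at least $3L$ chords are set aside. Each coordinate increases in total by an amount between $0$ and $6L$.

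We check that the chords closed in the jumps are covered. The red chord opened by a jump stays open during that jump, so it covers the blue chords. The red chords closed in (2) were opened before (1), and those closed in (4) were opened before (3). In both cases the top blue chord was opened during the preceding climb, and it covers them.

Each jump offers at least $L$ choices of a chord, and words of total weight $L$. So the handles have total weight at least $cL^8$. Now go from $(0,0)$ to $[6L,7L]^2$ in $L^2$ steps, build $g$ handles, go to $(1,0)$ in $k$ steps with $L^2\leq k\leq2L^2$, and close the last blue chord. By (DW), the initial and final parts each have total weight at least $cL^{-3}$. We obtain diagrams of genus $g$, with at most $(4g+3)L^2+2g$ chords, of total weight at least $cL^{8g-6}$. They are distinct, because the steps and jumps are recovered by splitting the diagram before each opening.
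\end{proof}

\section{Counting}\label{sec:counting}
From now on $g\geq1$ and $u=-2\cos\theta$. Bipolar orientations correspond to $\theta=\pi/3$.

\subsection{The exact formula}
All our series come from Kronecker's function
$$
\Phi(\zeta,\vartheta)=\tfrac12\cot\tfrac\zeta2+\tfrac12\cot\tfrac\vartheta2+2\sum_{j,k\geq1}p^{jk}\sin(k\zeta+j\vartheta)
$$
and from its translate
$$
\Psi(\zeta,\vartheta)=ie^{i\vartheta/2}\,\Phi(\zeta+\tfrac{ih}2,\vartheta)=\sum_{k\in\ZZ}\frac{e^{ik\zeta}}{2\sinh\frac{kh-i\vartheta}2}.
$$
Indeed, writing $\Phi_\vartheta$ and $\Psi_\vartheta$ for their odd parts in $\zeta$, a comparison of Fourier coefficients gives
\begin{gather*}
\Omega^{2\cos\vartheta}=-\tfrac12\big(\Phi_\vartheta'(\zeta-\zeta')+\Phi_\vartheta'(\zeta+\zeta')\big)\dd\zeta\,\dd\zeta',\qquad
f_u=\frac{\Psi_\theta}{4i\cos(\theta/2)},\\
z=\frac d2+ir\,\Psi(\zeta,\pi),\qquad N=\frac{(\Phi_\theta-\Phi_\pi)'(0)}{2-u},\qquad D=\frac{2+u}{\sin\theta}\,[\zeta^0]\Phi(\zeta,\theta).
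\end{gather*}
Let $E_j(\vartheta)$, for $j\geq0$, denote the coefficient of $(\zeta-\eps)^j$ in $\Phi$ or in $\Psi$. We use two facts. First, if $\vartheta\in\pi\QQ\setminus2\pi\ZZ$, then $E_j(\vartheta)$ is an Eisenstein series of weight $j+1$ in the variable $ih/2\pi$, hence a modular form for a congruence subgroup~\cite{Weil}. For $\Phi$ at $\eps=0$ with $6\vartheta\in2\pi\ZZ$, one can take the group $\Gamma_1(6)$. Second, $\Phi$ and $\Psi$ satisfy $\partial_\zeta\partial_\vartheta=\partial_h$ term by term, so that
\begin{equation}\label{eq:heat}
j\,\partial_\vartheta E_j=\partial_hE_{j-1}\qquad(j\geq1).
\end{equation}

At $u=-1$, the series $D=1+2p+4p^2+\cdots$ and $N=p+p^2+\cdots$ are thus modular forms of weights $1$ and $2$ for $\Gamma_1(6)$. With $\eta_j=p^{j/24}\prod_k(1-p^{jk})$, the series $F$ of the introduction has the known parametrization~\cite[case A]{Zagier}
$$
F(t_6)=\frac{\eta_2\eta_3^6}{\eta_1^2\eta_6^3}=1+2p+4p^2+\cdots,\qquad t_6=\frac{\eta_1^3\eta_6^9}{\eta_2^3\eta_3^9}=p-3p^2+\cdots,
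$$
in which $F(t_6)$ and $t_6F(t_6)^2$ are also modular forms of weights $1$ and $2$ for $\Gamma_1(6)$. A form of weight $k$ for this group is determined by its coefficients up to $p^k$. Hence $t=t_6$ and $D=F(t)$. Consequently, every meromorphic modular form of weight $k$ for a congruence subgroup is $F(t)^k$ times an algebraic function of $t$.

Take $\tau=\zeta-\eps$, and give the weight $j+1$ to $E_j$. Then $r^2$ has weight $-2$. The coefficients of $\tau^j$ in $Y$ and in $\Lambda/s=2ir^2Df_{-u}$ have weights $j+1$ and $j$, and that of $\tau^j\tau'^l$ in $R$ has weight $j+l+2$. These are the exponents with which the coefficients transform when $\tau$ is rescaled. Since $\cE_g$ is invariant under rescaling, it has weight $0$.

So $\cE_g=DQ$, where $Q$ is a rational function of weight $-1$ in series $E_j(\vartheta)$ with $j\geq1$ and $\vartheta\in\{\theta,\pi-\theta,\pi/2,\pi\}$. Its coefficients are analytic in $\theta$ near $\pi/3$, and its denominator is not identically zero at $\theta=\pi/3$. Since $Q$ vanishes there, $2B_g=D\,\partial_uQ$. Differentiating the coefficients of $Q$ contributes a modular function, that is, an algebraic function of $t$. By~\eqref{eq:heat}, differentiating $E_j$ contributes a form of weight $-j-1$ times $\partial_hE_{j-1}$. Write $E_{j-1}=\alpha F^j$ with $\alpha$ algebraic. Then
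$$
\partial_hE_{j-1}=\partial_ht\cdot F^{j-1}(\alpha'F+j\alpha F'),
$$
and $\partial_ht$ has weight $2$. The contribution is therefore a combination of $F$ and $F'$ with algebraic coefficients. As $F$ is D-finite, we obtain:

\begin{Theorem}[exact formula]\label{theo:exact}
For every $g\geq1$ there are algebraic functions $\alpha_0,\alpha_1,\alpha_2$ such that
$$
B_g(t)=\alpha_0(t)+\alpha_1(t)F(t)+\alpha_2(t)F'(t).
$$
In particular $(B_{g,n})_n$ satisfies a linear recurrence with polynomial coefficients.
\end{Theorem}

The same weight count shows that $Z_g(x;t)$ is algebraic when $\theta/\pi$ is rational and $x\in(0,3)\setminus\{1\}$.

\subsection{The dominant singularity}
\begin{claim}\label{claim:real}
For $-2<u<2$ and $h>0$, we have $f_u'(0)>0$, $f_u'(\pi)<0$ and $\partial_ht<0$.
\end{claim}
\begin{proof}
The first inequality is clear. For the second, the product formulas for $\cosh(\omega/2)$ and $\cosh\omega-\cos\theta$ give
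$$
\frac{\sinh(\omega/2)}{\omega\,(2\cosh\omega+u)}=\frac12\prod_{j\geq0}\Big(1+\frac{\omega^2}{(2j+1)^2\pi^2}\Big)^{-1}\sum_{j\in\ZZ}\frac1{\omega^2+(\theta+2\pi j)^2}.
$$
This is a positive mixture of functions $e^{-\sigma\omega^2}$. So $f_u'(\pi)$ is a positive mixture of sums $\sum_{k\geq1}(-1)^kk^2e^{-\sigma k^2}$. These are negative, because $\sum_{k\in\ZZ}(-1)^ke^{-\sigma k^2}=\prod_{j\geq1}\tanh(j\sigma/2)$ has a positive derivative in $\sigma$.

Suppose that $\partial_hd=0$ for some $h$. Let $w=\partial_hG\,\dd z$, the derivative being taken at fixed $z$, and use the number $u$ in place of the matrix $A$. By~\eqref{eq:Ghat},
$$
\wh w/\dd\zeta=\partial_\zeta z\,\partial_h\wh G-\partial_\zeta\wh G\,\partial_hz,
$$
where the derivatives in $h$ are now at fixed $\zeta$. This is even and holomorphic, so it vanishes by Lemma~\ref{lem:P}. Since $f'_u(\eps)\neq0$, we get $\partial_hz(0)=\partial_hz(\pi)=0$. This is impossible, since the complementary modulus
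$$
\frac{d/2-z(\pi)}{d/2-z(0)}=\prod_{j\geq1}\tanh^4\frac{(2j-1)h}4
$$
has a positive derivative. So $\partial_ht$ never vanishes, and it is negative for large $h$.
\end{proof}

The claim shows that $Y_\eps$ has an exactly double zero for all $h>0$. Hence $\cE_g$ and $\partial_u\cE_g$ are analytic at all $h>0$, for $u\in(-2,2)\setminus\{0\}$. It remains to let $h$ tend to $0$.

Put $\ell=\pi/h$. In what follows $\re\ell\to\infty$ with $\im\ell$ bounded, and $u$ stays in a small complex neighbourhood of a point of $(-2,2)\setminus\{0\}$; all estimates are uniform. We sum even meromorphic functions $\varphi(\omega)$ that decay exponentially in a sector around the real axis. In each case the pole of the upper half-plane closest to the real axis is simple. Call it $i\alpha$, and let $\varrho$ be its residue. Poisson summation and a shift of contour give
\begin{equation}\label{eq:poisson}
\begin{aligned}
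h\sum_{k\in\ZZ}\varphi(kh)&=\int_{\mathbb R}\varphi+(4\pi i\varrho+o(1))e^{-2\alpha\ell},\\
h\sum_{k\in\ZZ}(-1)^k\varphi(kh)&=(4\pi i\varrho+o(1))e^{-\alpha\ell}.
\end{aligned}
\end{equation}
For $D$ and $N$ we have $\alpha=\theta$, and we find
$$
hD=\frac{2+u}{\sin\theta}\big(\pi-\theta+(2\pi+o(1))e^{-2\theta\ell}\big),\qquad
h^2N=\frac{(\pi-\theta)^2-(4\pi\theta+o(1))e^{-2\theta\ell}}{2(2-u)}.
$$
Here we used $\int_{\mathbb R}\dd\omega/(2\cosh\omega+u)=(\pi-\theta)/\sin\theta$ and, after an integration by parts, its consequence $\int_{\mathbb R}\log\frac{2\cosh\omega+2}{2\cosh\omega+u}\,\dd\omega=(\pi-\theta)^2$. Therefore, with $t_c=1/(8x+8)$,
\begin{equation}\label{eq:tc}
1-\frac t{t_c}\sim\nu\,e^{-2\theta\ell},\quad \nu=\frac{4\pi^2}{(\pi-\theta)^2},\qquad\qquad r\ell\to r_0=\frac{2\sqrt2\,\pi\cos(\theta/2)}{\pi-\theta}.
\end{equation}

We now use the local coordinate $\xi$ defined by $\zeta=\eps+ih\xi$, with $|\xi|<1/4$. At $\eps=\pi$, the sums defining $f_u$, $f_{-u}$ and $z$ are alternating, with $\alpha$ equal to $\theta$, $\pi-\theta$ and $\pi$ respectively. By~\eqref{eq:poisson},
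$$
2irf_u=\Big(\frac{r_0\sin\theta\xi}{\cos(\theta/2)}+o(1)\Big)e^{-\theta\ell},\qquad z-\frac d2=\big(-4r_0\cos\pi\xi+o(1)\big)e^{-\pi\ell}.
$$
Hence
\begin{equation}\label{eq:limY}
e^{(\pi+\theta)\ell}\,Y_\pi\to\frac{8\pi r_0^2}{\cos(\theta/2)}\sin\theta\xi\,\sin\pi\xi,\qquad
e^{(\pi-\theta)\ell}\Lambda_\pi\to\frac{r_0}{\sin(\theta/2)}\sin(\pi-\theta)\xi .
\end{equation}
At $\eps=0$, the convergence of Riemann sums shows that the coefficients of $\Lambda_0$ and $Y_0$ have finite limits, the leading one of $Y_0$ being nonzero. In the same way all coefficients of $R$ stay bounded. For $\eps=\eps'=\pi$, the regular part of $\Omega^\lambda$ tends to
\begin{equation}\label{eq:limR}
R^\lambda(\xi,\xi')=\int_0^\infty\omega\Big(\frac{2\sinh\omega}{2\cosh\omega-\lambda}-1\Big)\cosh\omega\xi\,\cosh\omega\xi'\,\dd\omega .
\end{equation}

Consider a term of $(*)$. If all its factors $1/Y$ are at $\eps=\pi$, its exponential order is $e^{2\theta\gamma\ell}$, where
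$$
2\theta\gamma=(2g-1)(\pi+\theta)-(\pi-\theta),\qquad\text{that is,}\qquad \gamma=1+(g-1)(1+\pi/\theta).
$$
Moving a factor $1/Y$ to $\eps=0$ costs $e^{-(\pi+\theta)\ell}$. If $\Lambda$ moves with it we regain only $e^{(\pi-\theta)\ell}$. So all other terms are negligible, and
\begin{equation}\label{eq:lim}
e^{-2\theta\gamma\ell}\,\cE_g(u,h)\longrightarrow e_g(u).
\end{equation}
The limit $e_g(u)$ is the output of the recursion run at $\eps=\pi$ only, with the data~\eqref{eq:limY}, \eqref{eq:limR} and $s=\sqrt{t_c}$. Since the convergence is uniform in complex $u$ and $\cE_g(-1,h)=0$, we also get
\begin{equation}\label{eq:limder}
e_g(-1)=0,\qquad e^{-2\theta\gamma\ell}\,\partial_u\cE_g(-1,h)\longrightarrow e_g'(-1).
\end{equation}

\begin{Lemma}\label{lem:transfer}
Put $c_g(x)=e_g(u)\,\nu^\gamma/\Gamma(\gamma)$ and $c_g=c_g'(0)/2$. Then, for $x\in(0,3)\setminus\{1\}$,
$$
Z_{g,n}(x)=(c_g(x)+o(1))\,t_c^{-n}n^{\gamma-1},\qquad B_{g,n}=(c_g+o(1))\,8^nn^{4g-4}.
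$$
\end{Lemma}
\begin{proof}
Let $H$ be $Z_g(x;\cdot)$ or $B_g$; in the latter case take $x=0$ in $t_c$ and $\gamma$. By Theorem~\ref{theo:param}, Claim~\ref{claim:real} and~\eqref{eq:tc}, $H$ continues analytically along $[0,t_c)$. By Pringsheim's theorem its radius of convergence is at least $t_c$.

Next, we have $H=2t\,\partial_t\big(H^\circ(\sigma(t))\big)$, where $H^\circ$ has nonnegative coefficients and $\sigma$ is as follows. For $Z_g$, remove leaves as long as possible. The map is recovered by inserting a plane tree in each corner, with a weight $x$ per edge, so $\sigma=t\,\mathrm{Cat}(xt)^2$ with $\mathrm{Cat}$ the Catalan series. For $B_g$, erase the vertices of degree $2$. This preserves $\beta$, so $\sigma=t/(1-t)$. In both cases $H^\circ$ counts the reduced maps, with their weights divided by twice their number of edges. The series $\sigma$ converges beyond $t_c$, and $|\sigma(t)|<\sigma(t_c)$ when $|t|=t_c$ and $t\neq t_c$. So $H$ is analytic at these points.

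By~\eqref{eq:tc}, $\log(1-t/t_c)=\log\nu-2\theta\ell+o(1)$ on half-strips of any width. By Rouch\'e's theorem, $\ell$ is then an analytic function of $t$ in a neighbourhood of $t_c$ slit along $[t_c,\infty)$. There, \eqref{eq:lim} and~\eqref{eq:limder} show that $(1-t/t_c)^\gamma H(t)$ tends to $\Gamma(\gamma)c_g(x)$, respectively $\Gamma(\gamma)c_g$. Since $\gamma\geq1$, the transfer theorem~\cite[Theorem~VI.3]{FS} applies.
\end{proof}

\subsection{The constants}
Use the coordinate $\pi\xi$ in the limit data. For $\lambda=2\cos\vartheta$, the bracket in~\eqref{eq:limR} is $2\sum_{j\geq1}e^{-j\omega}\cos j\vartheta$. So the coefficients of $R^\lambda$ are rational multiples of Bernoulli polynomials in $\vartheta/2\pi$. The constant prefactors of $Y_\pi$ and of $\Lambda_\pi/2s$ become
$$
\frac{64\cos(\theta/2)}{(1-\theta/\pi)^2}\qquad\text{and}\qquad \frac{8\cos(\theta/2)}{1-\theta/\pi}.
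$$
By $(*)$ the cosine occurs to an even power, and $4\cos^2(\theta/2)=2-u$. Hence
\begin{equation}\label{eq:rational}
e_g(u)\text{ is a rational function of $u$ and $\theta/\pi$ with rational coefficients},
\end{equation}
whose denominator is a product of powers of $u$, $2-u$ and $\theta/\pi$.

\begin{claim}\label{claim:pos}
For $0<u<2$ we have $e_g(u)>0$.
\end{claim}
\begin{proof}
We run the limit recursion in the coordinate $\tau=\sin(\pi\xi/2)$, and check that all data have nonnegative coefficients. Recall that
$$
\sin(c\arcsin\tau)=c\,\tau\;{}_2F_1\big(\tfrac{1+c}2,\tfrac{1-c}2;\tfrac32;\tau^2\big).
$$
For $\Lambda_\pi$ we have $c=2-2\theta/\pi\in(0,1)$, so all odd coefficients are positive. For $\sin\theta\xi$ we have $c=2\theta/\pi\in(1,2)$, so all odd coefficients after the first are negative. As $\sin\pi\xi\,\dd\xi=\frac4\pi\tau\,\dd\tau$, the series $1/Y_\pi$ has nonnegative coefficients.

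Next, we have
$$
\frac1{\xi^2}+\int_0^\infty\omega(\tanh\omega-1)\cosh\omega\xi\,\dd\omega=\sum_{j\in\ZZ}\frac{(-1)^j}{(\xi-2j)^2}=\frac{\pi^2\cos(\pi\xi/2)}{4\sin^2(\pi\xi/2)}.
$$
Averaging the values at $\xi\pm\xi'$ shows that the limit of $\Omega^0$ is $\frac12\dd_\tau\dd_{\tau'}\log\frac{\tau-\tau'}{\tau+\tau'}$. Its regular part in the coordinate $\tau$ is zero. By~\eqref{eq:spectral}, the limit of $R\,\dd\tau\,\dd\tau'$ is therefore
$$
\int_0^\infty\frac{2\omega\sinh\omega}{4\cosh^2\omega-u^2}\Big(A+\frac{A^2}{2\cosh\omega}\Big)\cosh\omega\xi\,\cosh\omega\xi'\,\dd\omega\;\dd\xi\,\dd\xi'.
$$
It has nonnegative coefficients, because $\xi=\frac2\pi\arcsin\tau$ does.

The sums over colours only produce powers of $u>0$, so every term of $(*)$ is nonnegative. One of them is positive: start from the term $1/(4\tau^2)$ of~\eqref{eq:diag} at the colour $0$, and use the product $\wh w^1\wh w^{g-1}$ in~\eqref{eq:rec} at each later stage.
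\end{proof}

By~\eqref{eq:rational}, $e_g$ is meromorphic in a neighbourhood of $(-2,2)$. It is not identically zero, so it has finitely many zeros in $[-1,0]$. Together with Lemma~\ref{lem:transfer} this gives:

\begin{Theorem}[asymptotic formula for the Potts model]\label{theo:potts}
Let $g\geq1$. For all $x\in(1,3)$, and for all but finitely many $x\in(0,1)$, the constant $c_g(x)$ is positive and
$$
Z_{g,n}(x)\sim c_g(x)\,(8x+8)^n\,n^{(1+\pi/\theta)(g-1)},\qquad \theta=\arccos\frac{1-x}2.
$$
\end{Theorem}

Let us compute the constant for the torus, in the coordinate $\xi$, with $\psi=\theta-\pi/2$. We have $R^{2\cos\vartheta}(0,0)=\frac12(\pi-\vartheta)^2-\frac{\pi^2}6$, and the eigenvalues of $A$ are $u$, $-u$, and $0$ with multiplicity $u^2-1$. So the trace of $R(0,0)$ is $\psi^2-(1+u^2)\pi^2/24$. By~\eqref{eq:diag}--\eqref{eq:Zres},
\begin{align*}
e_1(u)&=\frac{\pi-\theta}{8\pi^2u}\Res_{\xi=0}\frac{\sin(\pi-\theta)\xi}{\sin\theta\xi\,\sin\pi\xi}\Big(\frac{1+u^2}{4\xi^2}+\psi^2-\frac{(1+u^2)\pi^2}{24}\Big)\\
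&=\frac{(\pi-\theta)^2}{8\pi^3\theta u}\Big(\psi^2+\frac{(1+u^2)\pi\psi}{12}\Big),
\end{align*}
so that
\begin{equation}\label{eq:torus}
c_1(x)=\frac{\psi\,\big(12\psi+\pi(1+u^2)\big)}{24\pi\theta u}.
\end{equation}
As a check, $T_M(2,2)=2^n$ and $c_1(2)=1/24$, in agreement with the classical estimate $12^n/24$ for the number of toroidal maps~\cite{BC86}. One also sees that $c_1(0)=0$.

We finally return to bipolar orientations. If $c_g$ were zero, then by Lemma~\ref{lem:transfer} the sum in Lemma~\ref{lem:lower} would be $o(L^{8g-6})$. Hence $c_g>0$. At $u=-1$ we have $\theta/\pi=1/3$, $\partial_u(\theta/\pi)=1/(\pi\sqrt3)$, $\nu=9$ and $\gamma=4g-3$. Since $e_g(-1)=0$, it follows that
$$
c_g=\frac{9^{4g-3}}{2\,(4g-4)!}\,e_g'(-1).
$$
By~\eqref{eq:rational} and~\eqref{eq:torus}, we conclude:

\begin{Theorem}[asymptotic formula for bipolar orientations]\label{theo:baxter}
For every $g\geq1$ there is a positive constant $c_g\in\QQ+\QQ\sqrt3/\pi$ such that
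$$
B_{g,n}\sim c_g\,8^n\,n^{4g-4}.
$$
In particular $B_{1,n}\sim\dfrac{2\sqrt3-\pi}{48\pi}\,8^n$.
\end{Theorem}

\end{document}
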